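# Abelian varieties over number fields with no power isogenous to a Jacobian

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge 8$ we prove that there are absolutely simple abelian varieties of dimension $g$ over $\overline{\mathbb Q}$, no power of which is isogenous to a product of Jacobians. This answers a question of de Gaay Fortman and Schreieder. In every sufficiently large dimension we also obtain examples over $\mathbb Q$, which are not absolutely simple. The proof combines the Galois action on torsion points with a quantitative tropical Torelli theorem whose constant does not depend on the genus.

## 1. Introduction

A Jacobian means the Jacobian of a smooth projective curve. Isogenies are taken over an algebraically closed field and need not respect polarizations.

### Known results

Katz and Oort asked whether, for $g\geq4$, there are abelian varieties of dimension $g$ over $\overline{\mathbb Q}$ that are not isogenous to a Jacobian. Chai and Oort [CO] proved this assuming the André–Oort conjecture, and Tsimerman [T1] proved it unconditionally. Masser and Zannier [MZ] found Hodge generic examples over number fields of bounded degree, and Shankar and Tsimerman [ST] gave another proof. Tsimerman [T2] found examples that are not quotients of any Jacobian of dimension at most $2g-1$.

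For powers, the best results were the following.

* De Gaay Fortman and Schreieder [FS] proved that no power of a very general complex principally polarized abelian variety of dimension $g\ge4$ is isogenous to a product of Jacobians. They asked whether there are abelian varieties over $\overline{\mathbb Q}$ with no power isogenous to a Jacobian. See [FS, Remark 1.6], which also refers to partial results of Chen, Lu and Zuo.
* De Gaay Fortman and Shankar [FSh] found examples over $\overline{\mathbb Q(t)}$ when $g\ge16$ is a power of $2$. They asked for Hodge generic examples over that field, and obtained them for a bounded range of powers.

### New results

**Theorem A.** *For every $g\ge8$ there are a number field $K$ and a principally polarized abelian variety $A/K$ of dimension $g$ with the following properties.*

1. *The image of $\operatorname{Gal}(\overline{\mathbb Q}/K)$ acting on the Tate module of $A$ contains $\operatorname{Sp}_{2g}(\widehat{\mathbb Z})$. In particular, $A$ is Hodge generic and $\operatorname{End}(A_{\overline{\mathbb Q}})=\mathbb Z$.*
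2. *For no $k\ge1$ is $A^k$ isogenous to a product of Jacobians. The same holds for $A^k\times A'$, for any abelian variety $A'/\overline{\mathbb Q}$ with good reduction everywhere.*

*The degree $[K:\mathbb Q]$ can be fixed in terms of $g$ so that these $A$ are Zariski dense in $\mathcal A_g$ and lie in infinitely many isogeny classes.*

**Theorem B.** *In every sufficiently large dimension there is an abelian variety over $\mathbb Q$, no power of which is isogenous over $\overline{\mathbb Q}$ to a product of Jacobians.*

Theorem A answers the question of [FS]. It also answers that of [FSh] for $g\ge 8$: take the geometric generic point of a curve in $\mathcal A_g$ through $[A]$, and use that a Jacobian with good reduction specializes to a product of Jacobians. Our method does not decide the dimensions $4\le g\le7$.

### Method

We follow the strategy by which Zarhin [Za] shows that certain Prym varieties are not Jacobians, even when polarizations are ignored. A large Galois action on torsion points forces the endomorphism ring to be small. This determines all polarizations, so a numerical obstruction for canonically polarized Jacobians applies to the unpolarized variety.

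Zarhin uses the $(1-\zeta_3)$-torsion and the eigenvalues of an automorphism. We use all the torsion and the monodromy pairings at finitely many primes. As in [MZ], the Galois action turns one hypothetical Jacobian into many constraints. Here they say that many quadratic forms on one fixed lattice all come from metric graphs. (Monodromy pairings are used as an obstruction in a different way in [EFS].)

The difficulty is that both the power $k$ and the degree of the isogeny are unbounded. Sections 2 and 3 give an obstruction that is uniform in both. Section 4 turns it into a criterion for abelian varieties, and Section 5 constructs varieties satisfying the criterion.

## 2. Edge lengths of cographic forms

Let $M\neq0$ be a lattice with dual $L$. Let $\mathcal X$ be the set of primitive vectors of $M$ up to sign. We regard elements of $\operatorname{Sym}^2M_{\mathbb R}$ as quadratic forms on $L_{\mathbb R}$, and write $q\ge q'$ if $q-q'$ is positive semidefinite.

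A positive definite form $q$ is *cographic* if there are a finite graph $X$ with edge lengths $\ell_e>0$ and an isomorphism $L\cong H_1(X,\mathbb Z)$ such that
$$q=\sum_e \ell_e\,x_e^2 .$$
Here $x_e\in M$ assigns to a cycle the coefficient of the oriented edge $e$.

We normalize $X$ without changing $q$. Glue its components at a vertex and contract all bridges. Whenever $x_e=\pm x_{e'}$ with $e\ne e'$, contract $e'$ and add its length to that of $e$. Then the $x_e$ are distinct elements of $\mathcal X$, and every nonempty cut has at least three edges. We write
$$q=\sum_{x\in\mathcal X}\ell_x(q)\,x^2,$$
where $\ell(q)$ is the vector of edge lengths, extended by zero.

A normalized graph has the following three properties.

**(G1)** *Every $y\in L_{\mathbb R}$ is the mean of a finitely supported random point $z\in L$ with $x_e(z)\in\{\lfloor x_e(y)\rfloor,\lceil x_e(y)\rceil\}$ for all $e$.*

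This holds because a polytope of circulations with integer bounds has integer vertices.

**(G2)** *Any $j$ of the vectors $x_e$ span a space of dimension at least $j/3$.*

To see this, contract all the other edges. The dimension in question is the first Betti number of the resulting graph. That graph has $j$ edges, and it has either one vertex or minimum degree at least three.

**(G3)** *Every function from the edges to $[1,2]$ is a nonnegative linear combination of indicator functions of circuits.*

By Seymour's theorem [Se], a nonnegative function $w$ is such a combination if and only if $w(e)\le w(C\setminus\{e\})$ for every cut $C$ and every $e\in C$. This condition holds here because $|C|\ge3$.

We next extend the total edge length to all positive definite forms. Put
$$D_q(y)=\inf\mathbb E\,q(z-y),\qquad \delta(q)=6\int_{L_{\mathbb R}/L}D_q(y)\,dy .$$
The infimum is over finitely supported random points $z\in L$ with mean $y$, and $dy$ has total mass one. The function $D_q$ is periodic, and it is continuous because $D_q+q$ is convex. Directly from the definition, $D_q(y)$ is monotone, superadditive and homogeneous of degree one in $q$. Thus $\delta$ is positive, monotone, concave, homogeneous of degree one and $\operatorname{GL}(M)$-invariant.

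Let $b(s)=\{s\}(1-\{s\})$, where $\{s\}$ is the fractional part. An integer-valued random variable with mean $s$ has variance at least $b(s)$. Equality holds if its values lie in $\{\lfloor s\rfloor,\lceil s\rceil\}$. Since $\int_0^1b=1/6$, property (G1) gives, for cographic $q$,
$$D_q(y)=\sum_x\ell_x(q)\,b(x(y)),\qquad \delta(q)=\sum_x\ell_x(q). \tag{1}$$

**Lemma 2.1.** *Let $q,q_1,\dots,q_m$ be cographic, with $q\ge q_1+\dots+q_m$. Then*
$$\Big\|\ell(q)-\sum_i\ell(q_i)\Big\|_1\le69\Big(\delta(q)-\sum_i\delta(q_i)\Big).$$

*Proof.* Put $a=\ell(q)-\sum_i\ell(q_i)$. Let $P$ and $N$ be the total masses of the positive and negative parts of $a$. Put $\Delta=P-N$, which equals $\delta(q)-\sum_i\delta(q_i)$.

Since $D_q\ge\sum_iD_{q_i}$, formula (1) gives $\sum_xa_xb(x(y))\ge0$ for all $y$. Let $U\subset M_{\mathbb Q}$ be a subspace. Integrating over the subtorus $U^\perp/(U^\perp\cap L)$ gives $\sum_{x\notin U}a_x\ge0$. Equivalently,
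$$\sum_{x\in U}a_x\le\Delta. \tag{2}$$

Every $x$ with $a_x>0$ is an edge vector of $q$. List these vectors in order of decreasing $a_x$, and keep each one that is linearly independent of its predecessors. By (G2), at least a third of every initial segment is kept. Summation by parts shows that the resulting independent set $I$ satisfies $\sum_{x\in I}a_x\ge P/3$.

Select each element of $I$ independently with probability $1/6$, and let $U$ be the span of the selected elements. A vector $x$ with $a_x<0$ is not proportional to any element of $I$. If it lies in the span of $I$, its expansion therefore involves at least two elements. So it lies in $U$ with probability at most $1/36$. Taking expectations in (2) gives
$$P/18-N/36\le\Delta.$$
Since $P=N+\Delta$, we get $N\le34\Delta$. Hence $\|a\|_1=2N+\Delta\le69\Delta$. ∎

The proof applies to any choices of normalized graphs. Taking $m=1$ and $q_1=q$ shows that $\ell(q)$ depends only on $q$. The lemma is thus a quantitative form of the tropical Torelli theorem of Caporaso and Viviani [CV]. Its proof is suggested by the classical fact that a finite union of independent sets of characters is a Sidon set.

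**Lemma 2.2.** *Let $q\ge q'$ be cographic. For any numbers $w_x\in[1,2]$,*
$$\sum_{x:\ \ell_x(q)>0}w_x\big(\ell_x(q)-\ell_x(q')\big)\ge0.$$

*Proof.* By (G3), there are oriented circuits $c_i\in L$ and numbers $s_i\ge0$ such that $T(x)=\sum_is_i\,x(c_i)^2$ equals $w_x$ whenever $\ell_x(q)>0$. Then
$$0\le\sum_is_i(q-q')(c_i)=\sum_xT(x)\big(\ell_x(q)-\ell_x(q')\big).$$
The terms with $\ell_x(q)=0$ are nonpositive, so they may be discarded. ∎

## 3. A finite set of forms that tests all lattices

Identify $\mathbb R^g\otimes\mathbb R^k$ with the space of $g\times k$ matrices, on which $G=\operatorname{SL}_g(\mathbb R)$ acts from the left. A symmetric $g\times g$ matrix $Q$ defines an element $Q\otimes1\in\operatorname{Sym}^2(\mathbb R^g\otimes\mathbb R^k)$. It is the form $y\mapsto\operatorname{tr}(y^TQy)$ on the dual space.

**Theorem 3.1.** *For every $g\ge8$ there is a finite set $\mathcal S_g$ of positive definite symmetric integer $g\times g$ matrices with the following property. Let $k\ge1$, and let $M\subset\mathbb R^g\otimes\mathbb R^k$ be a full lattice whose stabilizer in $\operatorname{SL}_g(\mathbb Z)$ has finite index. Then there are $Q\in\mathcal S_g$ and $\gamma\in\operatorname{SL}_g(\mathbb Z)$ such that $\gamma Q\gamma^T\otimes1$ is not cographic for $M$.*

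If all these forms were cographic, their normalized edge lengths would give an equivariant family of probability measures on $\mathcal X$. We show that invariance of Haar measure forces such a family to vary at an average rate of at least $(g-1)/2$, whereas Section 2 bounds this rate by $3.48$.

*Proof.* Let $t>0$ be small. **All implied constants, and the required smallness of $t$, depend only on $g$.** For symmetric matrices put $\|Z\|=(\operatorname{tr}Z^2)^{1/2}$.

**Step 0: the test set.** Choose a compact set $C\subset G$ whose image in $\operatorname{SL}_g(\mathbb Z)\backslash G$ has invariant probability measure at least $1-t^2$. Call $h\in G$ *good* if $h\in\operatorname{SL}_g(\mathbb Z)C$.

By compactness, there is a finite set $\mathcal S$ of positive definite rational matrices such that
$$\mathcal N=\{\gamma Q\gamma^T:\ Q\in\mathcal S,\ \gamma\in\operatorname{SL}_g(\mathbb Z)\}$$
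has the following property.

$(*)$ *If $h$ is good and $Y$ is symmetric with $\|Y-I\|\le1/2$, there is $Y'$ with $\|Y'-Y\|\le t^2$ and $hY'h^T\in\mathcal N$.*

Being cographic is invariant under positive scaling, so we can clear denominators at the end. It suffices to show that $\mathcal S$ has the asserted property when $t$ is small enough.

Suppose that, for some $k$ and $M$, the form $Q\otimes1$ is cographic for every $Q\in\mathcal N$. Write $\ell(Q)$ and $\delta(Q)$ for $\ell(Q\otimes1)$ and $\delta(Q\otimes1)$. Let $\Gamma\subset\operatorname{SL}_g(\mathbb Z)$ be the stabilizer of $M$. All integrals below are with respect to the right invariant probability measure on $\Gamma\backslash G$.

The set $\mathcal N$ lies in a lattice of symmetric matrices. So for each $h\in G$ we can choose $Q(h)\in\mathcal N$ minimizing $\|h^{-1}Q(h)h^{-T}-I\|$. Make this choice measurably on a fundamental domain for $\operatorname{SL}_g(\mathbb Z)$, and extend it by $Q(\gamma h)=\gamma Q(h)\gamma^T$. For $x\in\mathcal X$ put
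$$f_x(h)=\frac{\ell_x(Q(h))}{\delta(Q(h))},\qquad S_x(h)=\frac{h^{-1}xx^Th^{-T}}{\operatorname{tr}(h^{-1}xx^Th^{-T})}.$$
Then $f(h)$ is a probability vector, and $S_x(h)$ is a positive semidefinite $g\times g$ matrix of trace one. Both $f_x(h)$ and $S_x(h)$ are unchanged when $(x,h)$ is replaced by $(\gamma x,\gamma h)$ with $\gamma\in\Gamma$.

**Step 1: a lower bound for the variation of $f$.** Let $(Z_i)$ be an orthonormal basis of the symmetric matrices of trace zero, and put $a_i=\exp(tZ_i/2)\in G$. Define a function on $\Gamma\backslash G$ by
$$\Psi(h)=\sum_i\sum_x\big(f_x(ha_i)-f_x(h)\big)\operatorname{tr}\big(Z_iS_x(h)\big).$$
It satisfies $|\Psi|=O(1)$. By invariance of the measure,
$$\int\Psi=\int\sum_xf_x(h)\sum_i\operatorname{tr}\Big(Z_i\big(S_x(ha_i^{-1})-S_x(h)\big)\Big)\,dh .$$
With $S=S_x(h)$ we have
$$\operatorname{tr}\big(Z_iS_x(ha_i^{-1})\big)=\frac{\operatorname{tr}(Z_ie^{tZ_i}S)}{\operatorname{tr}(e^{tZ_i}S)}=\operatorname{tr}(Z_iS)+t\big(\operatorname{tr}(Z_i^2S)-(\operatorname{tr}Z_iS)^2\big)+O(t^2).$$
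Moreover,
$$\sum_iZ_i^2=\Big(\frac{g+1}2-\frac1g\Big)I,\qquad\sum_i(\operatorname{tr}Z_iS)^2=\operatorname{tr}(S^2)-\frac1g\le1-\frac1g .$$
It follows that
$$\int\Psi\ge\frac{g-1}{2}\,t-O(t^2). \tag{3}$$

**Step 2: on average, $\delta$ is nearly affine.** Put
$$\delta_h(Y)=\delta(hYh^T)/\delta(hh^T).$$
This is a concave function of $Y$ with $\delta_h(I)=1$. Monotonicity and homogeneity give $|\delta_h(Y)-\delta_h(Y')|=O(\|Y-Y'\|)$ for $Y,Y'$ near $I$.

We claim that, for fixed positive definite $Y$,
$$\int\log\delta_h(Y)\,dh=\tfrac1g\log\det Y. \tag{4}$$
By homogeneity we may assume $Y=aa^T$ with $a\in G$. The integrand is then $u(ha)-u(h)$, where $u(h)=\log\delta(hh^T)$, and it is bounded by monotonicity. If $u$ is truncated at $\pm r$, the corresponding difference has integral zero and satisfies the same bound. Letting $r\to\infty$ proves (4).

Put $n=g(g+1)/2$. Fix symmetric matrices $V_0,\dots,V_n$ with sum zero whose convex hull contains the ball of radius $3$ about $0$. Define
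$$\kappa(h)=1-\frac1{n+1}\sum_j\delta_h(I+tV_j),\qquad\eta(h)=\kappa(h)+t^2.$$
Concavity gives $\kappa\ge0$. By (4) and the inequality $1-s\le-\log s$,
$$\int\eta\le t^2-\frac1{g(n+1)}\sum_j\log\det(I+tV_j)=O(t^2). \tag{5}$$
The terms linear in $t$ cancel because $\sum_jV_j=0$.

**Step 3: the edge lengths are nearly affine.** Fix a good $h$, and write $f_x=f_x(h)$ and $\eta=\eta(h)$. Call $Y$ *admissible* if $hYh^T\otimes1$ is cographic. For such $Y$ put
$$\ell^h(Y)=\ell(hYh^T)/\delta(hh^T).$$
Lemmas 2.1 and 2.2 apply to $\ell^h$ and $\delta_h$. The matrix $Y_*=h^{-1}Q(h)h^{-T}$ is admissible and satisfies $\|Y_*-I\|\le t^2$. Hence $\ell^h(Y_*)=(1+O(t^2))f$.

By $(*)$, choose admissible $Y_j$ within $t^2$ of $I+tV_j$. They are the vertices of a simplex $\Sigma$ containing the ball of radius $2t$ about $I$. Let $F$ be the affine map with $F(Y_j)=\ell^h(Y_j)$, and write
$$F_x(Y)=F_x(I)+\operatorname{tr}\big(R_x(Y-I)\big),\qquad R=\sum_xR_x .$$
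The matrices $R_x$ are symmetric, and only finitely many are nonzero.

We have $Y_j\le cY_0$ for some $c=1+O(t)$. Lemma 2.1 therefore gives $\|\ell^h(Y_j)-\ell^h(Y_0)\|_1=O(t)$. Since $t^{-1}(\Sigma-I)$ is close to a fixed nondegenerate simplex,
$$\sum_x\|R_x\|=O(1). \tag{6}$$

The function $\epsilon(Y)=\delta_h(Y)-\sum_xF_x(Y)$ is concave on $\Sigma$ and vanishes at the vertices. At the barycenter $\bar Y=I+O(t^2)$, its value is $\kappa(h)+O(t^2)$. If $Y=\sum_jc_jY_j$ is a convex combination of the vertices, then
$$\bar Y=\frac1{n+1}Y+\sum_j\frac{1-c_j}{n+1}Y_j .$$
So $\epsilon(Y)\le(n+1)\epsilon(\bar Y)=O(\eta)$. If $Y$ is also admissible, apply Lemma 2.1 to $Y$ and the nonzero $c_jY_j$. This gives
$$\|\ell^h(Y)-F(Y)\|_1\le69\,\epsilon(Y)=O(\eta).$$

Now let $Y=I+tZ+O(t^2)$ be admissible, with $\|Z\|\le1$. Applying the last estimate to $Y$ and to $Y_*$, and using (6), we obtain
$$\sum_x\big|\ell^h_x(Y)-f_x-t\operatorname{tr}(R_xZ)\big|=O(\eta). \tag{7}$$
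In particular,
$$\delta_h(Y)=1+t\operatorname{tr}(RZ)+O(\eta). \tag{8}$$
By $(*)$, such a $Y$ exists for every symmetric $Z$ with $\|Z\|\le 1$.

We deduce three estimates, valid for every unit vector $v\in\mathbb R^g$:
$$\sum_x|\operatorname{tr}R_x-f_x|=O(\eta/t),\qquad v^TRv\ge-O(\eta/t),\qquad\sum_{x:\,f_x=0}|v^TR_xv|=O(\eta/t). \tag{9}$$
For the first, apply (7) to $Y=(1+t/\sqrt g)Y_*$ and use the homogeneity of $\ell^h$. For the second, take $Z=vv^T$ in (8) and use the monotonicity of $\delta_h$. For the third, take $Z=\pm vv^T$ in (7) and use $\ell^h_x\ge0$.

**Step 4: an upper bound for the gradients.** Let $\mu_x$ be the largest eigenvalue of $R_x$, and let $e_x$ be a corresponding unit eigenvector. We claim that
$$\sum_x\mu_x\le3.48+O(\eta/t). \tag{10}$$

For a unit vector $v$, choose an admissible $Y$ within $t^2$ of $I-tvv^T-2t^2I$. Then $Y\le(1-t^2)I\le Y_*$. Apply Lemma 2.2 to $Y_*\ge Y$, and use (7) and the last estimate in (9). After rescaling $v$, we find that
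$$\sum_xw_x\,v^TR_xv\ge-O(\eta/t)\,|v|^2 \tag{11}$$
for all $v\in\mathbb R^g$ and all choices of $w_x\in[1,2]$.

Let $v$ be a standard Gaussian vector. Choose $w_x=2$ if $|v\cdot e_x|\le1$, and $w_x=1$ otherwise. For a standard real Gaussian variable $\xi$, put
$$\alpha=\Pr(|\xi|\le1)<0.6827,\qquad\beta=\sqrt{2/(\pi e)}>0.4839.$$
Integration by parts gives $\mathbb E[\xi^2\mathbf 1_{|\xi|\le1}]=\alpha-\beta$. Therefore
$$\mathbb E[w_xvv^T]=(1+\alpha)I-\beta\,e_xe_x^T .$$
Taking expectations in (11) yields
$$(1+\alpha)\operatorname{tr}R-\beta\sum_x\mu_x\ge-O(\eta/t).$$
By (9), $\operatorname{tr}R=1+O(\eta/t)$. Since $1.6827/0.4839<3.48$, this proves (10).

**Step 5: the contradiction.** Keep $h$ good. By $(*)$ applied to $a_i^2$, and by the minimizing property of $Q(ha_i)$, we have
$$Y^{(i)}:=h^{-1}Q(ha_i)h^{-T}=I+tZ_i+O(t^2).$$
Also $f(ha_i)=\ell^h(Y^{(i)})/\delta_h(Y^{(i)})$. Put $R'_x=R_x-f_xR$. Then (6), (7) and (8) give
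$$\sum_x\big|f_x(ha_i)-f_x-t\operatorname{tr}(R'_xZ_i)\big|=O(\eta).$$

Writing $S_x=S_x(h)$, we have
$$\sum_i\operatorname{tr}(R'_xZ_i)\operatorname{tr}(Z_iS_x)=\operatorname{tr}(R'_xS_x)-\tfrac1g\operatorname{tr}R'_x .$$
By (9), $\sum_x|\operatorname{tr}R'_x|=O(\eta/t)$ and $\operatorname{tr}(RS_x)\ge-O(\eta/t)$. Since $\operatorname{tr}(R_xS_x)\le\mu_x$, we conclude from (10) that
$$\Psi(h)\le t\sum_x\operatorname{tr}(R_xS_x)+O(\eta)\le3.48\,t+O(\eta(h)).$$

The points that are not good have measure at most $t^2$, and $\Psi=O(1)$. So (3) and (5) give
$$\frac{g-1}2\,t\le3.48\,t+O(t^2).$$
For $g\ge8$ this is false once $t$ is small enough in terms of $g$ alone. ∎

## 4. A criterion for abelian varieties

By a *place* we mean an embedding $w:\overline{\mathbb Q}\to\overline{\mathbb Q}_p$. Valuations are normalized so that $p$ has valuation one. Fix a compatible system of primitive roots of unity in $\overline{\mathbb Q}$.

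For an abelian variety $B/\overline{\mathbb Q}$, let $TB=\varprojlim B[m]$. Let $M_w(B)$ be the cocharacter lattice of the torus in the Raynaud uniformization of $B$ at $w$. We use the following standard facts; see [FC, Chapters II–III] and [SGA7, Exposé IX].

**(U1)** The functor $M_w$ is additive, and $M_w(B)=0$ exactly when $B$ has good reduction at $w$. The torsion of the torus identifies $M_w(B)\otimes\widehat{\mathbb Z}$ functorially with a direct summand of $TB$. This summand is isotropic for the Weil pairing of any polarization. In particular,
$$M_w(B)=M_w(B)_{\mathbb Q}\cap TB\quad\text{inside }TB\otimes\mathbb Q. \tag{12}$$

**(U2)** The valuation identifies the period lattice, tensored with $\mathbb Q$, with $M_w(B)_{\mathbb Q}$. A homomorphism $\lambda:B\to B^\vee$ maps periods to characters, and so defines a bilinear form on $M_w(B)_{\mathbb Q}$. This form is additive in $\lambda$ and compatible with pullback. For a polarization it is symmetric and positive definite, and we denote the dual form by $q_w(B,\lambda)\in\operatorname{Sym}^2M_w(B)_{\mathbb Q}$. For a principal polarization, $q_w(B,\lambda)$ is Grothendieck's monodromy pairing.

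**(U3)** If $(B,\lambda)$ is a product of canonically polarized Jacobians and $M_w(B)\ne0$, then $q_w(B,\lambda)$ is cographic for $M_w(B)$. The graph is the union of the dual graphs of semistable reductions of the curves. The edge lengths are the thicknesses of the nodes.

A principally polarized abelian variety $A$ of dimension $g$ has *type $Q$ at $w$* if $M_w(A)$ has rank $g$ and has a basis in which $q_w(A)$ has matrix $Q$. If $A$ is defined over a number field $K\subset\overline{\mathbb Q}$, this depends only on the prime of $K$ below $w$.

**Theorem 4.1.** *Let $A/K$ be a principally polarized abelian variety of dimension $g\ge8$. Assume that*

1. *the image of $\operatorname{Gal}(\overline{\mathbb Q}/K)$ acting on $TA$ contains $\operatorname{Sp}_{2g}(\widehat{\mathbb Z})$;*
2. *for each $Q\in\mathcal S_g$ there is a prime $v_Q$ of $K$ at which $A$ has type $Q$.*

*Let $A'/\overline{\mathbb Q}$ be an abelian variety, possibly zero, with good reduction at all places above the primes $v_Q$. Then for no $k\ge1$ is $A^k\times A'$ isogenous to a product of Jacobians.*

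*Proof.* A geometric endomorphism of $A$ commutes with an open subgroup of $\operatorname{Sp}_{2g}(\widehat{\mathbb Z})$, so it is a scalar. Thus $\operatorname{End}(A_{\overline{\mathbb Q}})=\mathbb Z$. Since $A$ is simple and has bad reduction at places where $A'$ has good reduction, $A$ is not an isogeny factor of $A'$.

Suppose that $A^k\times A'\to B$ is an isogeny to a product of Jacobians, with canonical polarization $\lambda_B$. By the preceding paragraph, the pullback of $\lambda_B$ is the product of a polarization on $A'$ and a polarization $\lambda_A\otimes P$ on $A^k$. Here $P$ is a positive definite symmetric $k\times k$ matrix. At every place $w$ above some $v_Q$, the isogeny therefore gives identifications
$$M_w(B)_{\mathbb Q}=M_w(A)_{\mathbb Q}\otimes\mathbb Q^k,\qquad q_w(B,\lambda_B)=q_w(A)\otimes P^{-1}. \tag{13}$$

Fix a symplectic basis $e_1,\dots,e_g,e'_1,\dots,e'_g$ of $TA$. Identify $\mathbb Q^g$ with the $\mathbb Q$-span of $e_1,\dots,e_g$. The isogeny embeds $\mathbb Q^g\otimes\mathbb Q^k$ in $TB\otimes\mathbb Q$. Put
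$$M=(\mathbb Q^g\otimes\mathbb Q^k)\cap TB.$$
This lattice is commensurable with $\mathbb Z^g\otimes\mathbb Z^k$. Hence its stabilizer in $\operatorname{SL}_g(\mathbb Z)$ has finite index.

Let $Q\in\mathcal S_g$ and $\gamma\in\operatorname{SL}_g(\mathbb Z)$. Choose a place $w$ above $v_Q$, and a basis $m_1,\dots,m_g$ of $M_w(A)$ in which $q_w(A)$ has matrix $\gamma Q\gamma^T$. By (U1), the $m_i$ extend to a symplectic basis of $TA$. By assumption 1, some $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/K)$ acts symplectically and satisfies $\sigma m_i=e_i$ for all $i$. Because $\sigma$ preserves the Weil pairing, it fixes all roots of unity.

The place $w'=w\circ\sigma^{-1}$ also lies above $v_Q$. By transport of structure, $M_{w'}(A)$ has basis $e_1,\dots,e_g$, and $q_{w'}(A)$ has matrix $\gamma Q\gamma^T$ in this basis. Now (12) and (13) give
$$M_{w'}(B)=M,\qquad q_{w'}(B,\lambda_B)=\gamma Q\gamma^T\otimes P^{-1}.$$
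By (U3), this form is cographic for $M$.

Neither $M$ nor $P$ depends on $Q$ or $\gamma$. After a real change of basis in $\mathbb R^k$ that turns $P^{-1}$ into the identity, this contradicts Theorem 3.1. ∎

## 5. Construction of the examples

We use the following theorem of Zywina [Zy, Theorem 1.1]. Density refers to counting rational points by height.

> Let $\mathcal B$ be an abelian scheme of positive relative dimension over a nonempty open subset $U\subset\mathbb P^d_{\mathbb Q}$, where $d\geq1$. Let $\rho_{\mathcal B}$ be the representation of $\pi_1(U)$ on its adelic Tate module. There is a constant $c$ such that, for all $u\in U(\mathbb Q)$ in a set of density one, the Galois image of $\mathcal B_u$ has index at most $c$ in $\rho_{\mathcal B}(\pi_1(U))$.

As in [Zy] and [T2], we apply it to a Weil restriction.

**Proposition 5.1.** *Let $g\ge8$. There is an integer $D$ with the following property. For any sufficiently large distinct primes $p_Q$, indexed by $Q\in\mathcal S_g$, there are a number field $K$ of degree $D$ and a principally polarized $A/K$ of dimension $g$ such that:*

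1. *the Galois image on $TA$ contains $\operatorname{Sp}_{2g}(\widehat{\mathbb Z})$;*
2. *for each $Q$, there is one embedding $K\to\overline{\mathbb Q}_{p_Q}$ under which $A$ has type $Q$, and $A$ has good reduction under all the other embeddings $K\to\overline{\mathbb Q}_{p_Q}$.*

*The resulting points are Zariski dense in $\mathcal A_g$.*

*Proof.* We may scale $\mathcal S_g$ once and for all so that its matrices have even entries.

**A parameter space.** Let $\mathcal H$ be Mumford's quasi-projective moduli scheme over $\mathbb Z$ of principally polarized abelian schemes of dimension $g$ with a linear rigidification [GIT, Proposition 7.3]. Let $\mathcal A\to\mathcal H$ be the universal family.

The variety $H=\mathcal H_{\mathbb Q}$ is a torsor under a projective linear group over the moduli stack of principally polarized abelian varieties. So it is smooth and geometrically irreducible. Since that group is connected, the geometric monodromy of $\mathcal A$ is $\operatorname{Sp}_{2g}(\widehat{\mathbb Z})$, both over $H$ and over any dense open subset.

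Choose a smooth projective compactification $H\subset\overline H\subset\mathbb P^r$, and put $d=\dim H$. For some integer $N$, this spreads out to a compactification of $\mathcal H$ over $\mathbb Z[1/N]$.

**Degenerations.** Let $Q\in\mathcal S_g$. Mumford's construction [FC, Chapter III], with multiplicative period matrix $(z^{Q_{ij}})$, gives a principally polarized abelian scheme over $\mathbb Z[[z]][1/z]$. Its specialization at $z=p$ is an abelian variety over $\mathbb Q_p$ of type $Q$.

The ring $\mathbb Z[[z]][1/z]$ is a principal ideal domain, so this scheme admits a linear rigidification. After inverting $N$, we obtain a point of $\mathcal H$ with homogeneous coordinates in $\mathbb Z[[z]]$, not all divisible by $z$. Their constant terms define a point $b_Q\in\overline H(\mathbb Q)$. For every large prime $p$, substituting $z=p$ gives a point $x_{Q,p}\in H(\mathbb Q_p)$ of type $Q$ with the same reduction as $b_Q$.

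All points of $H(\mathbb Q_p)$ sufficiently close to $x_{Q,p}$ also have type $Q$. Indeed, use a smooth toroidal compactification of the moduli space [FC, Chapter IV, §§5–6]. The type of a point is determined by the stratum to which it reduces and by the valuations of local equations for the boundary divisors. These data are locally constant.

**A projection.** Choose a general linear projection $\varphi:\overline H\to\mathbb P^d$ over $\mathbb Q$. It is finite; let $D$ be its degree. The fibre through $b_Q$ is cut out by a general linear space of codimension $d$ through $b_Q$. Since $\overline H$ is smooth and $\dim(\overline H\setminus H)<d$, we can arrange, for all $Q$ at once, that
$$\varphi\text{ is étale at }b_Q,\qquad\varphi^{-1}(\varphi(b_Q))\setminus\{b_Q\}\subset H.$$
These properties persist modulo all large primes. Let $U\subset\mathbb P^d$ be a dense open set such that $H'=\varphi^{-1}(U)$ lies in $H$ and is étale over $U$.

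Let $p=p_Q$ be large. By Hensel's lemma, $\varphi$ maps the residue disc of $b_Q$ in $\overline H(\mathbb Q_p)$ homeomorphically onto that of $\varphi(b_Q)$. For $u$ in the latter disc, exactly one geometric point of $\varphi^{-1}(u)$ has the same reduction as $b_Q$. The others reduce into $\mathcal H$, so their abelian varieties have good reduction.

Hence $\varphi(x_{Q,p})$ has an open neighbourhood $\Omega_Q\subset\mathbb P^d(\mathbb Q_p)$ over which each fibre has one point of type $Q$, all its other points having good reduction. The set
$$\Omega=\{u\in U(\mathbb Q):\ u\in\Omega_Q\text{ for all }Q\}$$
has positive lower density, because it is defined by nonempty open conditions at finitely many distinct primes.

**The Galois image.** Apply Zywina's theorem to $\mathcal B=\operatorname{Res}_{H'/U}\mathcal A$. The representation $\rho_{\mathcal B}$ is induced from the representation $\rho_{\mathcal A}$ of $\pi_1(H')$. In particular,
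$$\ker\rho_{\mathcal B}\subset\ker\rho_{\mathcal A}\subset\pi_1(H').$$
It follows that, for $u$ in a set of density one and any closed point $x$ above $u$, the Galois image $G_x$ of $\mathcal A_x$ has index at most $c$ in $\rho_{\mathcal A}(\pi_1(H'))$. So $G_x\cap\operatorname{Sp}_{2g}(\widehat{\mathbb Z})$ has index at most $c$ in $\operatorname{Sp}_{2g}(\widehat{\mathbb Z})$.

The latter group is topologically finitely generated, so it has only finitely many closed subgroups of index at most $c$. Thus there is an integer $m\ge3$, independent of $u$, such that $G_x$ contains the principal congruence subgroup of level $m$ in $\operatorname{Sp}_{2g}(\widehat{\mathbb Z})$.

Now apply Hilbert's irreducibility theorem to the finite quotient of $\pi_1(U)$ acting on $\mathcal B[m]$. After we remove another set of density zero, $\varphi^{-1}(u)$ is a single closed point $x=\operatorname{Spec}K$, and the reduction of $G_x$ modulo $m$ contains $\operatorname{Sp}_{2g}(\mathbb Z/m)$. This finite group is perfect because $g\ge3$. Commutators in $G_x$ are symplectic, so $G_x\cap\operatorname{Sp}_{2g}(\widehat{\mathbb Z})$ surjects onto $\operatorname{Sp}_{2g}(\mathbb Z/m)$. Therefore $G_x\supset\operatorname{Sp}_{2g}(\widehat{\mathbb Z})$.

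Every $u\in\Omega$ outside a set of density zero thus gives a variety $A=\mathcal A_x$ with properties 1 and 2. These $u$ have positive lower density, so they are Zariski dense in $\mathbb P^d$. The corresponding points are then Zariski dense in $H$, and their images are Zariski dense in $\mathcal A_g$. ∎

**Proof of Theorem A.** Apply Theorem 4.1 to the varieties of Proposition 5.1. It remains to see that infinitely many isogeny classes occur. An isogeny class over $\overline{\mathbb Q}$ has bad reduction above only finitely many rational primes, while the $p_Q$ can be chosen arbitrarily large. ∎

**Proof of Theorem B.** Take $A/K$ from Proposition 5.1 with $g=8$, and view $K$ as a subfield of $\overline{\mathbb Q}$. Let $E$ be the elliptic curve $y^2=x^3-x$, which has good reduction everywhere over $\overline{\mathbb Q}$. For $j\ge0$ put
$$B_j=(\operatorname{Res}_{K/\mathbb Q}A)\times E^j .$$
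This is an abelian variety over $\mathbb Q$ of dimension $8D+j$. Over $\overline{\mathbb Q}$ it equals $A\times A''$, where
$$A''=E^j\times\prod_{\tau\ne\mathrm{id}}A^\tau$$
and $\tau$ runs over the embeddings $K\to\overline{\mathbb Q}$.

Let $w$ be a place above $p_Q$ at which $A$ has type $Q$. For $\tau\ne\mathrm{id}$, the embedding $w\circ\tau$ differs from $w|_K$. By Proposition 5.1(2), $A^\tau$ has good reduction at $w$, and hence so does $A''$. Theorem 4.1, with $A'=(A'')^k$, shows that $B_j^k$ is not isogenous to a product of Jacobians for any $k\ge1$. ∎
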